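# Deterministic approximation of polytope volumes and Gaussian orthant probabilities in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the volume of any polytope in $\mathbb R^n$ with polynomially many facets, to inverse polynomial relative error, in time $\exp(n^{3/4+o(1)})$. The same bound holds for the Gaussian measure of a polyhedron, and so for every multivariate normal orthant probability. If the smallest eigenvalue of the correlation matrix is at least inverse polylogarithmic and the standardized means are polynomially bounded, orthant probabilities can be approximated in quasi-polynomial time. The main tools are a derandomization of the Langevin algorithm and a bound on the number of linearly independent facets near a random point of a polytope.

## 1. Introduction

Koyama and Takemura [1] compute the orthant probability $\mathbb P(X_1\ge0,\dots,X_d\ge0)$ of a normal vector by integrating a system of differential equations, and they prove that its rank is $2^d$. The recursions of Plackett [2] and of Miwa, Hayter and Kuriki [3] also have at least exponential cost. We show that a deterministic algorithm with guaranteed relative error can avoid exponential cost. This holds even for the more general problem of polytope volume.

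### Previous results

Computing the volume of a polytope exactly is #P-hard [4]. Randomized algorithms approximate volumes and Gaussian measures of convex bodies in polynomial time, by work of Dyer, Frieze and Kannan [5] and many successors, such as [6]. The deterministic results are much weaker.

* **Oracle model.** Exponentially many queries are necessary (Elekes; Bárány and Füredi [7]). Dadush and Vempala [8] obtain a factor $(1+\varepsilon)^n$ in time $(1/\varepsilon)^{O(n)}$ for symmetric bodies.
* **General polytopes.** The oracle lower bound does not apply to explicit inequalities. Even so, the best known polynomial-time factor is $n^{O(n)}$ [9], as noted in [10, 11]. Barvinok and Rudelson [10] obtain a factor exponential in the number of facets minus the dimension.
* **Special families.** Approximation schemes exist for a cube cut by a fixed number of monotone constraints [12], and for truncated independent-set and matching polytopes [13]. Barvinok [14] treats Gaussian and exponential integrals with weak local interactions.
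* **Additive error.** Pseudorandom generators for polytopes [15] give additive error $\varepsilon$, with seed length polynomial in $1/\varepsilon$. This gives no relative guarantee for an exponentially small probability.

To my knowledge, no deterministic $2^{o(n)}$-time algorithm was known to achieve even a factor 2, either for all polytopes with $O(n)$ facets or for all $n$-dimensional orthant probabilities.

### New results

To *approximate $Z>0$ to accuracy $\varepsilon$* means to compute $\log Z$ with additive error at most $\varepsilon$. Throughout, $0<\varepsilon<1/2$. In Theorems 1–3 the input is rational, has bit length $b$, and has dimension at least 2.

**Theorem 1 (volume).** For every $\eta>0$ there are a constant $C_\eta$ and a deterministic algorithm with the following property. Given $m$ inequalities defining a full-dimensional polytope $K\subset\mathbb R^n$, it approximates $\operatorname{vol}K$ to accuracy $\varepsilon$ in time
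$$
b^{O(1)}\exp\!\Big(n^{3/4}\,(n/\varepsilon)^{\eta}\,\log^{C_\eta}(mn/\varepsilon)\Big).\tag{1}
$$

For $m,1/\varepsilon\le n^{O(1)}$, the exponent of $n$ is thus arbitrarily close to $3/4$, which is what we mean by $\exp(n^{3/4+o(1)})$. The time remains subexponential for up to $\exp(n^c)$ facets, with $c>0$ small.

**Theorem 2 (Gaussian probabilities).** Let $P\subset\mathbb R^n$ be a full-dimensional polyhedron given by $m\ge2$ inequalities. Let $X\sim N(\mu,\Sigma)$, with arbitrary $\mu$ and arbitrary positive definite $\Sigma$. Then $\mathbb P(X\in P)$ can be approximated deterministically to accuracy $\varepsilon$ in time (1).

**Theorem 3 (nondegenerate orthants).** Let $\Sigma$ be a $d\times d$ correlation matrix with $\Sigma\succeq\lambda I$, where $\lambda>0$. Put $N=d(1+\|\mu\|_\infty)/(\lambda\varepsilon)$. The orthant probability of $N(\mu,\Sigma)$ can be approximated deterministically to accuracy $\varepsilon$ in time $b^{O(1)}\exp(O(\lambda^{-1}\log^7N))$.

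All three rest on the following integration theorem.

**Theorem 4 (smooth integrals).** Fix $C_0$. Let $\kappa\ge1$ and $N\ge\max(n,m,\kappa,1/\varepsilon)$. Suppose that $a_1,\dots,a_m\in\mathbb R^n$ and smooth functions $\varphi_i:\mathbb R\to\mathbb R$ satisfy
$$
|a_i|^2\le\kappa,\qquad |\varphi_i'(0)|\le N,\qquad 0\le\varphi_i''\le N,
$$
$$
|\varphi_i^{(j+2)}(t)|\le C_0\,j!\,\Big(\varphi_i''(t)+\frac1{m\kappa}\Big)\qquad(j\ge1,\ t\in\mathbb R).\tag{2}
$$
Then
$$
\int_{\mathbb R^n}\exp\Big(-\frac{|x|^2}2-\sum_i\varphi_i(a_i\cdot x)\Big)\,dx
$$
can be approximated deterministically to accuracy $\varepsilon$ with $\exp(O(\kappa\log^6N))$ operations. An operation is a bit operation, or an evaluation to absolute precision $N^{-O(1)}$ of $a_i$, of $\varphi_i(0)$, or of $\varphi_i'(t)$ with $|t|\le N^{O(1)}$.

No sparsity or weak-interaction assumption is made, and the Hessian may be polynomially ill-conditioned.

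These are worst-case complexity results, and the algorithms are not proposed as practical competitors to [1]. Whether polytope volume has a deterministic polynomial-time approximation scheme remains open.

### Method and notation

Section 2 shows that every intermediate value of the Langevin algorithm is a very smooth function of the noise. The noise can therefore be replaced by a sum of moment-matching vectors, and all outcomes can be enumerated. This kind of generator is due to Kane [16], who used it for polynomial threshold functions. Condition (2) is a higher-order form of Bach's self-concordance condition for logistic regression [17].

Sections 3 and 4 reduce volume to smooth integrals. Each facet is either replaced by a soft wall of width about $\delta$, or *pinned*, meaning that we enumerate the value of its linear form. A Gaussian weight of variance $1/\delta$ is introduced in the same way, by pinning some coordinates. About $\delta n$ pins suffice, and Theorem 4 handles the remaining integral with $\kappa=\delta^{-3}$. The choice $\delta\approx n^{-1/4}$ balances the two costs.

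We write $B$ for the Euclidean unit ball and $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm. The letter $C$ denotes constants that may change from line to line. In Section 2 they may depend on $C_0$.

## 2. Derandomizing the Langevin algorithm

Put $U(x)=\sum_i\varphi_i(a_i\cdot x)$ and $V(x)=|x|^2/2+U(x)$. Then $I\preceq\nabla^2V\preceq\Lambda I$, where $\Lambda=1+N^3$.

Take a step size $h\le1/\Lambda$ and a number of steps $T$, with $1/h,T\le N^{O(1)}$. The map $\Theta(x)=x-h\nabla V(x)$ is 1-Lipschitz. For $g=(g_0,\dots,g_{T-1})\in\mathbb R^{nT}$ define
$$
x_0=0,\qquad x_{t+1}=\Theta(x_t)+\sqrt{2h}\,g_t,\qquad s_{t,i}=a_i\cdot x_t.\tag{3}
$$
Note that $|x_t|\le N^{O(1)}(1+|g|)$. We write $D^r$ for the tensor of $r$-th derivatives with respect to $g$.

### 2.1 Dimension-free derivative bounds

**Lemma 5.** Let $f$ be a coordinate of some $x_t$, or one of the $s_{t,i}$. For all $g$ and all $r\ge1$,
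$$
|D^rf(g)|\le(C_1\sqrt\kappa)^r\,r!,
$$
where $C_1$ depends only on $C_0$.

*Proof.* Fix $g$. Put $H_t=\nabla^2V(x_t)$ and $w_{t,i}=\varphi_i''(s_{t,i})+1/(m\kappa)$. Since $|a_i|^2\le\kappa$,
$$
\sum_iw_{t,i}(a_i\cdot v)^2\le v^\top H_tv\qquad(v\in\mathbb R^n).\tag{4}
$$

Consider any recursion $v_0=0$, $v_{t+1}=(I-hH_t)v_t+hf_t$. For $0<h\mu\le1$, convexity of the square gives
$$
((1-h\mu)v+hf)^2\le(1-h\mu)v^2+hf^2/\mu .
$$
Apply this in an eigenbasis of $H_t$ and sum over time. We obtain
$$
|v_t|^2+h\sum_{\tau<t}v_\tau^\top H_\tau v_\tau\le h\sum_{\tau<t}f_\tau^\top H_\tau^{-1}f_\tau .\tag{5}
$$

For a tensor $\omega\in(\mathbb R^{nT})^{\otimes r}$, let $v_t=D^rx_t[\omega]\in\mathbb R^n$. Let $M_r$ be the least number such that, for all $\omega$,
$$
\max_t|v_t|^2\le M_r^2|\omega|^2,\qquad h\sum_{t<T}\sum_iw_{t,i}(a_i\cdot v_t)^2\le M_r^2|\omega|^2 .\tag{6}
$$
The first inequality gives $|D^rf|\le\sqrt\kappa M_r$ for every $f$ in the statement.

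Differentiating (3) shows that $v_t$ satisfies a recursion of the above form. For $r=1$ the forcing term is $f_t=\sqrt{2/h}\,\omega_t$, so (4) and (5) give $M_1\le\sqrt2$.

For $r\ge2$, Faà di Bruno's formula gives $f_t=-\sum_i\xi_{t,i}a_i$, where
$$
\xi_{t,i}=\sum_{\pi:\,|\pi|\ge2}\varphi_i^{(|\pi|+1)}(s_{t,i})\,z^\pi_{t,i},\qquad z^\pi_{t,i}=\Big\langle\bigotimes_{A\in\pi}D^{|A|}s_{t,i},\ \omega\Big\rangle .
$$
Here $\pi$ runs over set partitions of $\{1,\dots,r\}$, and the factor indexed by $A$ occupies the tensor slots in $A$. By (4), Cauchy–Schwarz and (2),
$$
f_t^\top H_t^{-1}f_t\le\sum_i\frac{\xi_{t,i}^2}{w_{t,i}}\le C_0^2\sum_iw_{t,i}\Big(\sum_{|\pi|\ge2}(|\pi|-1)!\,|z^\pi_{t,i}|\Big)^2.\tag{7}
$$

Fix $\pi=\{A_1,\dots,A_p\}$. Write $\omega=\sum_\alpha\omega_\alpha\otimes e_\alpha$, where $\omega_\alpha$ occupies the slots $A_1$ and $(e_\alpha)$ is an orthonormal basis for the other slots. Cauchy–Schwarz gives
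$$
(z^\pi_{t,i})^2\le\prod_{j\ge2}\big(\kappa M_{|A_j|}^2\big)\sum_\alpha\langle D^{|A_1|}s_{t,i},\omega_\alpha\rangle^2 .
$$
Applying the second inequality of (6) to each $\omega_\alpha$ yields
$$
h\sum_{t,i}w_{t,i}(z^\pi_{t,i})^2\le\kappa^{p-1}\prod_{A\in\pi}M_{|A|}^2\,|\omega|^2 .
$$

Put $m_r=\sqrt\kappa M_r$. Combining the last bound with (4), (5), (7) and Minkowski's inequality gives
$$
m_1\le\sqrt{2\kappa},\qquad m_r\le C_0\sum_{|\pi|\ge2}(|\pi|-1)!\prod_{A\in\pi}m_{|A|}\quad(r\ge2).
$$
By induction, $m_r\le(2\kappa)^{r/2}r!\,F_r$, where $F(z)=\sum_{r\ge1}F_rz^r$ solves $F=z+C_0\sum_{p\ge2}F^p/p$. The inverse function theorem shows that $F$ is analytic near 0. Hence $F_r\le C^r$. ∎

### 2.2 Replacing one block of noise

Approximation by a polynomial in Gaussian $L^2$ does not by itself control a function under a different distribution. We therefore approximate the whole trajectory. The fact that the approximants nearly satisfy (3) can be certified by low-degree moments.

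**Lemma 6.** Let $R\ge2$ and $Q\ge C\kappa R^3$ be integers, with $C$ sufficiently large. Let $Y$ be standard Gaussian in $\mathbb R^{nT}$, and let $Y'$ have the same moments as $Y$ up to total degree $2R^2$. For every fixed $\bar g$,
$$
\Big|\mathbb E|x_T(\bar g+Y/\sqrt Q)|^2-\mathbb E|x_T(\bar g+Y'/\sqrt Q)|^2\Big|\le N^{O(1)}2^{-R}(1+|\bar g|).
$$
The exponent $O(1)$ does not depend on $R$ or $Q$.

*Proof.* Substitute $g=\bar g+y/\sqrt Q$ and regard everything as a function of $y$. Write $\mathbb E$ and $\|\cdot\|_p$ for $y=Y$, and $\mathbb E'$ for $y=Y'$.

The functions $f$ of Lemma 5 now satisfy $|D_y^rf|\le\beta^rr!$, with $\beta=C_1\sqrt{\kappa/Q}$. The assumption on $Q$ ensures $2\sqrt{2R}\,\beta R\le1/4$.

We use the Maurey–Pisier inequality [18]: for a smooth function $F$ with values in a Euclidean space and $p\ge2$,
$$
\|F-\mathbb EF\|_p\le2\sqrt p\,\big\||D_yF|\big\|_p .
$$
Let $f^{<R}$ be the part of the Hermite expansion of $f$ of degree less than $R$. The derivatives of $f-f^{<R}$ of orders $0,\dots,R-1$ have mean zero, and its $R$-th derivative is $D_y^Rf$. Applying the inequality $R$ times to this difference, and once to $f$, gives
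$$
\|f-f^{<R}\|_{2R}\le(2\sqrt{2R}\,\beta)^RR!\le4^{-R},\qquad\|f-\mathbb Ef\|_{2R}\le\tfrac14 .
$$
Put $p_t=x_t^{<R}$ and $c_{t,i}=\mathbb Es_{t,i}$. Since $a_i\cdot p_t=s_{t,i}^{<R}$,
$$
\|x_t-p_t\|_2\le\sqrt n\,4^{-R},\qquad\|a_i\cdot p_t-c_{t,i}\|_{2R}\le\tfrac12 .\tag{8}
$$

Define the residual $e_t=p_{t+1}-\Theta(p_t)-\sqrt{2h}\,g_t$. As $\Theta$ is 1-Lipschitz and $p_0=0$,
$$
\|e_t\|_2\le2\sqrt n\,4^{-R},\qquad |x_T-p_T|\le\sum_{t<T}|e_t|\quad\text{for every }y.\tag{9}
$$

Obtain $\tilde e_t$ from $e_t$ by replacing each $\varphi_i'$ with its Taylor polynomial of degree $R-1$ at $c_{t,i}$. By (2), the Taylor remainder at any real $s$ is at most $C_0N|s-c_{t,i}|^R$. Therefore, for every $y$,
$$
|e_t-\tilde e_t|^2\le W_t:=C_0^2N^4\sum_i(a_i\cdot p_t-c_{t,i})^{2R}.
$$
By (8), $\mathbb EW_t\le C_0^2N^54^{-R}$. Both $W_t$ and $|\tilde e_t|^2$ are polynomials of degree at most $2R^2$. Hence
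$$
\mathbb E'|e_t|^2\le2\mathbb E'\big(|\tilde e_t|^2+W_t\big)=2\mathbb E\big(|\tilde e_t|^2+W_t\big)\le4\mathbb E|e_t|^2+6\mathbb EW_t\le N^{O(1)}4^{-R}.
$$

By (9), $x_T-p_T$ has $L^2$ norm at most $N^{O(1)}2^{-R}$ under both distributions. The $L^2$ norm of $p_T$ is the same under both. So the two $L^2$ norms of $x_T$ differ by at most $N^{O(1)}2^{-R}$. Each is at most $N^{O(1)}(1+|\bar g|)$, and the lemma follows. ∎

### 2.3 Proof of Theorem 4

**A finite moment-matching distribution.** Put $k=2R^2$. In one dimension, take the Gauss–Hermite rule with $k+1$ nodes. Round the nodes to $k^{O(1)}$ bits and solve the Vandermonde system for the moments of degrees $0,\dots,k$. The original weights and node separations are at least $2^{-k^{O(1)}}$, so the new rational weights are still positive.

Now add one coordinate at a time. Take the product with the one-dimensional rule, and apply Carathéodory's elimination until the vectors of monomials of degree at most $k$ at the remaining nodes are linearly independent. At most $\binom{nT+k}{k}$ nodes remain, and Cramer's rule bounds the bit length of their weights. This constructs a distribution $Y'$ as in Lemma 6, with support size and construction time $N^{O(R^2)}$.

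**Second moments.** Let $\nu$ be the probability measure proportional to $e^{-V}$. Integration by parts and strong convexity give
$$
n=\mathbb E_\nu[x\cdot\nabla V]\ge\mathbb E_\nu|x|^2-|\nabla V(0)|\,\mathbb E_\nu|x|,
$$
so $\mathbb E_\nu|x|^2\le N^{O(1)}$. For standard Gaussian $g$, the Langevin convergence bound [19, Theorem 1] in Wasserstein distance states that
$$
W_2(\operatorname{law}x_T,\nu)\le(1-h)^T(\mathbb E_\nu|x|^2)^{1/2}+2\Lambda\sqrt{hn}.
$$
For any fixed $c$, we can thus choose $1/h,T\le N^{O(1)}$ so that $\mathbb E|x_T|^2$ is within $N^{-c}$ of $\mathbb E_\nu|x|^2$.

Write $g=Q^{-1/2}(Y_1+\dots+Y_Q)$ with independent standard Gaussians $Y_j$. Replace them one at a time by independent copies of $Y'$. At each replacement, condition on the other blocks and apply Lemma 6. Their contribution $\bar g$ satisfies $\mathbb E|\bar g|^2\le nT$. The total change in $\mathbb E|x_T|^2$ is at most $QN^{O(1)}2^{-R}$. This is at most $N^{-c}$ for suitable $R=O(\log N)$ and $Q=O(\kappa\log^3N)$.

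The resulting expectation is a weighted sum over
$$
N^{O(R^2Q)}=\exp(O(\kappa\log^6N))
$$
trajectories, which we enumerate. Every trajectory stays in a ball of radius $N^{O(1)}$. Rounding errors only add up along it, because $\Theta$ is 1-Lipschitz. So precision $N^{-O(1)}$ suffices.

**The integral.** For $\gamma\ge1$ put $Z(\gamma)=\int e^{-\gamma|x|^2/2-U(x)}dx$. The function $\log Z$ is convex. Its derivative is $-\frac12$ times the second moment of the corresponding probability measure, so it is monotone and bounded by $N^{O(1)}$.

Rescaling $x$ replaces $a_i$ by $a_i/\sqrt\gamma$ and preserves the hypotheses. We can therefore compute $(\log Z)'$ to any inverse polynomial accuracy.

We have $0\le U(x)-U(0)-\nabla U(0)\cdot x\le N^3|x|^2/2$. Together with Jensen's inequality, this gives
$$
-\frac{N^3n}{2\gamma}\le\log Z(\gamma)+U(0)-\frac n2\log\frac{2\pi}\gamma\le\frac{|\nabla U(0)|^2}{2\gamma}.
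$$
Thus $\log Z(\gamma_1)$ is known to within $\varepsilon/2$ for some $\gamma_1=N^{O(1)}$. A Riemann sum for $(\log Z)'$ on $[1,\gamma_1]$, with $N^{O(1)}$ points, then gives $\log Z(1)$ to within $\varepsilon$. ∎

## 3. Few independent facets lie near a random point

In this section and the next,
$$
K=\{x:a_i\cdot x\le1,\ i=1,\dots,m\},\qquad|a_i|\le1,
$$
is a polytope containing $B$. Put $s_i(x)=1-a_i\cdot x$, and let $X$ be uniform in $K$.

A typical point can be near a great many facets, since facets can be almost parallel. We show that few of the nearby facets can be quantitatively independent.

**Lemma 7.** Let $\mathcal U$ be the convex hull of 0 and at most $m$ points of $B$. For every $t>0$ and every integer $q\ge1$,
$$
\operatorname{vol}(K+t\,\mathcal U)\le m^{Cq}e^{tn/q}\operatorname{vol}K .
$$

*Proof.* We first use Maurey's sampling argument. A point of $\mathcal U$ is the mean of a random vertex, and the average of $q$ independent copies has mean squared error at most $1/q$. So $(m+1)^q$ translates of $q^{-1/2}B$ cover $\mathcal U$.

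Let $K_0=K\cap(-K)$ and let $G$ be standard Gaussian. The dual Sudakov inequality [20] says that $B$ is covered by $\exp(C(\mathbb E\|G\|_{K_0})^2/r^2)$ translates of $rK_0$. Here $\mathbb E\|G\|_{K_0}=\mathbb E\max_i|a_i\cdot G|\le\sqrt{2\log2m}$.

Taking $r=q^{-1/2}$, we cover $t\,\mathcal U$ by $m^{Cq}$ translates of $(t/q)K$. The same number of translates of $(1+t/q)K$ cover $K+t\,\mathcal U$. ∎

**Lemma 8.** Fix a subspace $E$ and numbers $\rho,\Delta>0$ and $0<\theta\le1$. Let $P$ be the orthogonal projection onto $E^\perp$, and put $u_i=Pa_i/\rho$. Call a set $S$ of $k$ indices *robust* if
$$
|u_i|\le1\quad(i\in S),\qquad\det(u_i\cdot u_j)_{i,j\in S}\ge\theta^{2k}.
$$
If $k\ge C(\theta^{-8}\Delta n+1)\log m$, then
$$
\mathbb P\big(\text{some robust $S$ has } s_i(X)\le\Delta\rho\text{ for all }i\in S\big)\le e^{-k}.
$$

*Proof.* Let $A\subset K$ be the event in question, which we may assume is nonempty. We construct an injective map that expands the volume of $A$ and moves points only slightly.

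Put $\tau=e^8\theta^{-8}$ and define the convex function
$$
\Psi=\max_{S\text{ robust}}\Psi_S,\qquad\Psi_S(x)=\frac\tau2\sum_{i\in S}\big(2\Delta-s_i(x)/\rho\big)_+^2 .
$$
Outside a finite union of algebraic hypersurfaces, $\Psi$ agrees locally with a single $\Psi_S$, and that function is locally quadratic. On this open set of full measure define $\Gamma(x)=x+P\nabla\Psi(x)$.

*Injectivity.* If $\Gamma(x)=\Gamma(x')$, then $x-x'\in E^\perp$. Hence, by convexity,
$$
0=|x-x'|^2+(\nabla\Psi(x)-\nabla\Psi(x'))\cdot(x-x')\ge|x-x'|^2 .
$$

*Image.* For $x\in K$, the displacement $\tau\sum_{i\in S}(2\Delta-s_i/\rho)_+u_i$ lies in $2\tau\Delta k\,\mathcal U$. Here $\mathcal U$ is the convex hull of 0 and those $u_i$ that lie in $B$.

*Jacobian.* At $x\in A$ the maximizing sum of squares is at least $k\Delta^2$, and each term is at most $4\Delta^2$. So the set $S'\subset S$ of nonzero terms has at least $k/4$ elements. Its Gram determinant is at least $\theta^{2k}$, because adjoining a vector of norm at most 1 cannot increase a Gram determinant. Therefore
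$$
\det D\Gamma=\det(I+P\,\nabla^2\Psi\,P)=\det\Big(I+\tau\sum_{i\in S'}u_iu_i^\top\Big)\ge\tau^{k/4}\theta^{2k}=e^{2k}.
$$

Change of variables and Lemma 7 now give
$$
e^{2k}\operatorname{vol}A\le\exp\big(Cq\log m+2\tau\Delta kn/q\big)\operatorname{vol}K .
$$
Take $q=\lfloor k/(2C\log m)\rfloor$, with $C$ as in Lemma 7. If the constant in the hypothesis is large enough, both terms in the exponent are at most $k/2$. ∎

## 4. The volume of a rounded polytope

We use a standard fact [21]. A convex body $K$ with centroid $c$ and covariance $\Sigma$ satisfies
$$
c+\Sigma^{1/2}B\subset K\subset c+(n+1)\Sigma^{1/2}B .\tag{10}
$$

**Proposition 9.** Theorem 1 holds for polytopes with $B\subset K$ and $\mathbb E|X|^2\le1000n$.

By (10), such a polytope lies in $rB$ for an integer $r=O(n^{3/2})$. It suffices to obtain accuracy $O(\varepsilon)$ for sufficiently small $\varepsilon$.

Fix an integer $J\ge8/\eta$. Put $N=mn/\varepsilon$ and $L=\log N$. Choose the following parameters:

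* $\delta\le1$ is a power of two in $[n^{-1/4},2n^{-1/4})$;
* $M=\lceil CN\rceil$, with $C$ a large absolute constant;
* $L_1=\log(mM/\varepsilon)=O(L)$ and $\Delta=\delta L_1$;
* $\theta$ is the largest power of two with $\theta^J\le\varepsilon/(nL_1)$.

Define a soft wall and a Gaussian weight by
$$
\chi(t)=(1+e^{-t})^{-M},\qquad v(t)=e^{-\delta(1+t^2)/2}.
$$
We have $1-\chi(t)\le Me^{-t}$ for all $t$, and $\chi(t)\le2^{-M}$ for $t\le0$.

### 4.1 A partition of unity

Given a set $S\subset[m]$ of *pinned* facets, assign a level $\ell_i\in\{0,\dots,J\}$ to each facet as follows.

1. Start with $E=\{0\}$.
2. For $\ell=0,\dots,J-1$, scan the unprocessed indices in increasing order. If $\operatorname{dist}(a_i,E)>\theta^{\ell+1}$, *process* $i$: set $\ell_i=\ell$, and if $i\in S$ replace $E$ by $E+\mathbb Ra_i$.
3. Process all remaining indices in order, at level $J$.

Let $E_\ell$ be the subspace at the start of level $\ell$. Then
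$$
\operatorname{dist}(a_i,E_{\ell_i})\le\theta^{\ell_i}.\tag{11}
$$
At level 0 this is the bound $|a_i|\le1$. At later levels it holds because $i$ was skipped at the previous level.

Put $\chi_i(x)=\chi\big(s_i(x)/(\delta\theta^{\ell_i})\big)$. For $S\subset[m]$ and $I\subset[n]$, define
$$
F_{S,I}(x)=\prod_{i\in S}(1-\chi_i(x))\prod_{i\notin S}\chi_i(x)\ \prod_{j\in I}(1-v(x_j))\prod_{j\notin I}v(x_j).
$$

The next index to be processed, and its level, depend only on which earlier processed indices belong to $S$. So $F_{S,I}(x)$ is the probability of the outcome $(S,I)$ in the following experiment. Pin facet $i$, when it is processed, with probability $1-\chi_i(x)$. Independently, put each $j$ in $I$ with probability $1-v(x_j)$. Consequently
$$
\sum_{S,I}F_{S,I}(x)=1\qquad\text{for all }x\in\mathbb R^n .\tag{12}
$$

### 4.2 Few pins suffice

**Lemma 10.** There is an explicit $k\le n^{3/4}(n/\varepsilon)^{8/J}L^{O(J)}$ such that
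$$
\sum_{|S|,|I|\le k}\int_KF_{S,I}\ge(1-5\varepsilon)\operatorname{vol}K .
$$

*Proof.* Run the experiment at the uniform random point $X$. Put
$$
k_0=\lceil C(\theta^{-8}\Delta n+1)L\rceil,\qquad k_{\ell+1}=\lceil4\log(m+1)\rceil\,k_\ell .
$$
We exclude three events, each of probability at most $\varepsilon$.

(a) Some pinned facet has $s_i(X)>\Delta\theta^{\ell_i}$. This has probability at most $mMe^{-\Delta/\delta}=\varepsilon$.

(b) Some facet has $s_i(X)\le\varepsilon/n$. This has probability $1-(1-\varepsilon/n)^n\le\varepsilon$.

(c) For some $\ell<J$ and some subspace $E$ spanned by at most $\sum_{j<\ell}k_j$ of the normals, the event of Lemma 8 occurs with $\rho=\theta^\ell$ and $k=k_\ell$. For $\ell=0$ there is one such subspace. For $\ell\ge1$ there are at most $(m+1)^{2k_{\ell-1}}\le e^{k_\ell/2}$. The probability is therefore at most $\sum_\ell e^{-k_\ell/2}\le\varepsilon$.

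Suppose that none of these events occurs. No facet is pinned at level $J$, since $\Delta\theta^J\le\varepsilon/n$.

We claim that each level $\ell<J$ has fewer than $k_\ell$ pins. Otherwise, take the first level where this fails, and its first $k_\ell$ pinned normals. Project them onto $E_\ell^\perp$ and divide by $\theta^\ell$. The resulting vectors have norm at most 1, by (11). Their Gram–Schmidt lengths exceed $\theta$, by the processing rule. They therefore form a robust set, and their slacks are at most $\Delta\theta^\ell$. This is event (c), a contradiction. Hence $|S|\le2k_{J-1}$, which has the required size.

It remains to bound $|I|$. Borell's lemma [22] gives $\mathbb P(|X|>Ct\,\mathbb E|X|)\le e^{-t}$ for log-concave $X$ and $t\ge1$. So $|X|\le C\sqrt nL$, except with probability $\varepsilon$. Given such an $X$, the number $|I|$ is a sum of independent Bernoulli variables with total mean at most $\delta(n+|X|^2)/2=O(\delta nL^2)$. By Chernoff's bound, $|I|=O(\delta nL^2)$, except with probability $\varepsilon$. ∎

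### 4.3 The slices are smooth integrals

Fix $S,I$ with $|S|,|I|\le k$. Let $E$ now be the span of the $a_i$ with $i\in S$ and the coordinate vectors $e_j$ with $j\in I$. For $z\in E\cap rB$ put
$$
G_{S,I}(z)=\int_{E^\perp}F_{S,I}(z+y)\,dy .
$$
If $E^\perp=\{0\}$, this is just $F_{S,I}(z)$.

The factors indexed by $S$ and $I$ do not depend on $y$. The product $\prod_{j\notin I}v(z_j+y_j)$ equals $e^{-\delta|y|^2/2}$ times an explicit constant that is at most 1.

Let the columns of $O$ be an orthonormal basis of $E^\perp$, and substitute $y=Oy'/\sqrt\delta$. For $i\notin S$, the factor $\chi_i$ becomes $\exp(-\varphi_i(\tilde a_i\cdot y'))$, where
$$
\tilde a_i=\frac{O^\top a_i}{\delta^{3/2}\theta^{\ell_i}},\qquad\varphi_i(t)=M\log\big(1+e^{t-t_i}\big),\qquad t_i=\frac{s_i(z)}{\delta\theta^{\ell_i}} .
$$
By (11), $|\tilde a_i|^2\le\delta^{-3}\le n^{3/4}$. Also $|\varphi_i'|\le M$ and $\varphi_i''(t)=M/(4\cosh^2((t-t_i)/2))$.

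For real $t$ and complex $|\zeta|\le1$,
$$
|\cosh((t+\zeta)/2)|\ge e^{-1/2}\cos(1/2)\cosh(t/2).
$$
Cauchy's estimates therefore give (2) with an absolute constant $C_0$. By Theorem 4, we can approximate $G_{S,I}(z)$ to accuracy $\varepsilon$ in time $b^{O(1)}\exp(O(n^{3/4}L^6))$.

### 4.4 The algorithm

Both $\log\chi$ and $\log(1-\chi)$ are $M$-Lipschitz. For the second, use $1-\chi(t)\ge(1+e^t)^{-1}$. The derivatives of $\log v$ and $\log(1-v)$ are $O(|t|)$. So every $\log F_{S,I}$ is $\Lambda$-Lipschitz on $(r+1)B$, for some $\Lambda=N^{O(1)}$. Put $\iota=\varepsilon/(\Lambda+n)$.

For each pair $(S,I)$, choose a rational orthogonal basis of $E$ with lengths in $[\iota/(2n),\iota/n]$. It generates a lattice whose cells have diameter at most $\iota$. Let $c_{S,I}$ be their volume. The algorithm approximates, term by term,
$$
\widehat V=\sum_{|S|,|I|\le k}c_{S,I}\sum_zG_{S,I}(z).
$$
The inner sum is over lattice points $z\in rB$ with $s_i(z)\ge0$ for all $i\in S$.

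Since $\dim E\le2k$, there are $N^{O(k)}$ terms. The running time is therefore within (1). All terms are positive, so approximating each to accuracy $\varepsilon$ approximates $\widehat V$ to accuracy $\varepsilon$.

To compare $\widehat V$ with $\operatorname{vol}K$, write $\widehat V=V_{\rm in}+V_{\rm out}$, splitting each integral according to whether $z+y\in K$.

If $z+y\notin K$, then an unpinned constraint is violated, so $F_{S,I}(z+y)\le2^{-M}e^{-\delta|y|^2/2}$. By the choice of $M$,
$$
V_{\rm out}\le2^{m+n}(2r+2)^n(2\pi/\delta)^{n/2}2^{-M}\le\varepsilon\operatorname{vol}B\le\varepsilon\operatorname{vol}K .
$$

Now let $z'$ lie in the cell of a lattice point $z$. Because $B\subset K$,
$$
z'+y\in(1-\iota)K\ \Longrightarrow\ z+y\in K\ \Longrightarrow\ z'+y\in(1+\iota)K .
$$
The middle condition also implies that $z$ occurs in the sum. Integrating over the cells gives
$$
e^{-\varepsilon}\sum_{|S|,|I|\le k}\int_{(1-\iota)K}F_{S,I}\ \le\ V_{\rm in}\ \le\ e^{\varepsilon}\sum_{|S|,|I|\le k}\int_{(1+\iota)K}F_{S,I}.
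$$
By (12), the right side is at most $e^{2\varepsilon}\operatorname{vol}K$. By (12) and Lemma 10, the left side is at least $e^{-\varepsilon}(1-6\varepsilon)\operatorname{vol}K$. This proves Proposition 9. ∎

## 5. Deterministic rounding: proof of Theorem 1

We round a slowly growing sequence of bodies, as randomized volume algorithms do [23], with Proposition 9 in place of sampling. Say that a polytope is in *good position* if it contains $B$ and its uniform point satisfies $\mathbb E|X|^2\le100n$.

**Moments from volumes.** Let $K\subset rB$ be in good position, with $r=O(n^{3/2})$. For $u,u'\in\{0,e_1/r,\dots,e_n/r\}$, define
$$
K_{u,u'}=\{(x,t,t'):x\in K,\ -2\le t\le2+u\cdot x,\ -2\le t'\le2+u'\cdot x\}.
$$
This polytope contains the unit ball of $\mathbb R^{n+2}$, and its fibers over $K$ have areas between 9 and 25. So Proposition 9 applies to it. Moreover,
$$
\operatorname{vol}K_{u,u'}/\operatorname{vol}K=\mathbb E(4+u\cdot X)(4+u'\cdot X).
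$$
Thus $O(n^2)$ calls with accuracy $n^{-O(1)}$ give the centroid $c$ and covariance $\Sigma$ of $K$ to any prescribed inverse polynomial precision. By (10), $(n+1)^{-2}I\preceq\Sigma\preceq100nI$. We therefore obtain $\Sigma^{-1/2}$ to such precision as well.

**The sequence.** Let $K$ be arbitrary. The weak Löwner–John algorithm [9, §4.6] finds, in deterministic polynomial time, a rational affine map after which $B\subset K\subset n^{O(1)}B$. Put
$$
K_j=K\cap[-r_j,r_j]^n,\qquad r_j=(1+1/n)^j/n .
$$
Then $K_0$ is a cube, which scaling puts in good position. We have $K_j=K$ for some $j=O(n\log n)$, and
$$
K_j\subset K_{j+1}\subset(1+1/n)K_j .
$$

Let $c$ and $\Sigma$ be the centroid and covariance of $K_j$. Since $0\in K_j$, (10) gives $|\Sigma^{-1/2}c|\le n+1$. The volumes in the last display differ by a factor of at most $e$. Hence
$$
\mathbb E_{K_{j+1}}|\Sigma^{-1/2}(X-c)|^2\le e\,\mathbb E_{K_j}\big|\Sigma^{-1/2}((1+\tfrac1n)X-c)\big|^2\le e(1+\tfrac1n)^2(n+1)\le10n .
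$$
By this and (10), the map $x\mapsto2\Sigma^{-1/2}(x-c)$ sends $K_{j+1}$ to a body that contains $2B$ and has second moment at most $40n$. Up to an orthogonal transformation, this body does not depend on the affine coordinates in which $c$ and $\Sigma$ are computed.

Given a good position of $K_j$, we compute an approximation of this map with $O(\log n)$-bit entries. It puts $K_{j+1}$ in good position. After $O(n\log n)$ steps, $K$ is in good position, and the composite map has polynomial bit length. Apply Proposition 9 once more and divide by the absolute determinant of the composite map.

The rounding calls use accuracy $n^{-O(1)}$ with an absolute exponent. Running them with a sufficiently small constant multiple of $\eta$ keeps the total time within (1). ∎

## 6. Gaussian probabilities

### Proof of Theorem 2

A rational $LDL^\top$ factorization, followed by scaling by powers of two, reduces the problem to computing
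$$
\int_Pe^{-q(x)}dx,\qquad q(x)=\tfrac12\sum_jc_jx_j^2,\quad1\le c_j\le4,
$$
up to an explicit factor. Find the minimizer of $q$ on $P$ exactly, by polynomial-time convex quadratic programming [24], and translate it to 0. Up to another explicit factor, the integrand becomes $e^{-f}$. Here $f(x)=u\cdot x+q(x)$, with $0\in P$ and $u\cdot x\ge0$ on $P$.

We use the following observation twice. Let $f\ge0$ be a convex function on a full-dimensional convex subset of $\mathbb R^p$, with $p\le2n$. Suppose that $f$ has a zero and bounded sublevel sets, and put $A(t)=\operatorname{vol}\{f\le t\}$. Then
$$
\int e^{-f}=\int_0^\infty e^{-t}A(t)\,dt,\tag{13}
$$
where $A$ is nondecreasing and, by convexity, $A(t)/t^p$ is nonincreasing. The integral is at least $e^{-t}A(t)$ for every $t$. For $t\ge p$ we have $A(t)\le(t/p)^pA(p)\le e^{t/2}A(p)$. So, with $H=C(n+\log(1/\varepsilon))$, the ranges $t<\varepsilon$ and $t>H$ contribute only an $O(\varepsilon)$ fraction of (13). In particular, the set $\{f>H\}$ carries only an $O(\varepsilon)$ fraction of $\int e^{-f}$.

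First, this lets us restrict to the cube $|x_j|\le\lceil\sqrt{2H}\rceil$. Let $P'$ be the intersection of $P$ with this cube. On the cube, approximate $c_jx_j^2/2$ to within $\varepsilon/n$ by the maximum $q_j(x_j)$ of $(n/\varepsilon)^{O(1)}$ tangent lines, including the tangent at 0.

Since $e^{-q_j(x_j)}=\int_{q_j(x_j)}^\infty e^{-y_j}dy_j$, the integral now has the form (13) with $p=2n$ and
$$
A(t)=\operatorname{vol}\Big\{(x,y):x\in P',\ y_j\ge q_j(x_j)\ \text{for all } j,\ u\cdot x+\sum_jy_j\le t\Big\}.
$$
This is the volume of a polytope with $m+(n/\varepsilon)^{O(1)}$ inequalities.

Second, apply the observation to this integral. It suffices to approximate $A(t)$ on a geometric grid in $[\varepsilon,H]$ of ratio $1+\varepsilon/n$, because $A$ changes by a factor of at most $e^{2\varepsilon}$ between consecutive points. This takes polynomially many calls to Theorem 1. ∎

### Proof of Theorem 3

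Let $A_i$ be the rows of $(\Sigma-\lambda I)^{1/2}$, so that $|A_i|\le1$. Write $X_i=\mu_i+A_i\cdot G+\sqrt\lambda\,G_i'$, with independent standard Gaussian vectors $G$ and $G'$. If $\Phi$ is the standard normal distribution function, then
$$
\mathbb P(X\ge0)=\mathbb E\prod_i\Phi\Big(\frac{\mu_i+A_i\cdot G}{\sqrt\lambda}\Big).
$$

Put $\psi=-\log\Phi$. It is classical that $0<\psi''<1$, and hence $|\psi'(t)|\le1+|t|$. Let $\gamma=C\sqrt{\log N}$, with $C$ large. We claim that, for every real $t$, the function $\psi''$ is holomorphic on the disc $|z-t|\le1/\gamma$ and satisfies there
$$
|\psi''(z)|\le C\big(\psi''(t)+1/N\big).\tag{14}
$$

*Case $t\le1$.* Let $W_t$ have density proportional to $e^{tw-w^2/2}$ on $w\ge0$. The identity $\Phi(z)=\Phi'(z)\int_0^\infty e^{zw-w^2/2}dw$ gives
$$
\psi''(t+\zeta)=1-\partial_\zeta^2\log\mathbb Ee^{\zeta W_t}.
$$
The variable $W_t$ is stochastically dominated by $W_1$. So $|\mathbb Ee^{\zeta W_t}-1|\le1/2$ on a disc of absolute radius, and $\psi''$ is uniformly bounded on the disc of half that radius. Also, $\psi''(t)=1-\operatorname{Var}W_t$ is positive and continuous, and tends to 1 as $t\to-\infty$. It is therefore bounded below on $t\le1$. This proves (14) in this case.

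*Case $t\ge1$.* On the disc we have $|\Phi(z)|\ge1/2$, $|\Phi'(z)|\le1$ and $|\Phi'(z)|\le C\Phi'(t)e^{t/\gamma}$. The formula $\psi''=(\Phi'/\Phi)(z+\Phi'/\Phi)$ then gives
$$
|\psi''(z)|\le Ct\,\Phi'(t)e^{t/\gamma},\qquad\psi''(t)\ge t\,\Phi'(t).
$$
The upper bound is $O(\psi''(t))$ for $t\le\gamma$, and $O(1/N)$ for $t>\gamma$. This proves (14).

Now set
$$
a_i=\frac{\gamma A_i}{\sqrt\lambda},\qquad\varphi_i(t)=\psi\Big(\frac{\mu_i}{\sqrt\lambda}+\frac t\gamma\Big),\qquad\kappa=\frac{\gamma^2}\lambda .
$$
Cauchy's estimates and (14) give (2), because $1/(\gamma^2N)\le1/(d\kappa)$. The other hypotheses of Theorem 4 hold with $N^{O(1)}$ in place of $N$. The running time is $b^{O(1)}\exp(O(\lambda^{-1}\log^7N))$. ∎
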